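\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{condition}[theorem]{Condition}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\renewcommand{\d}{\mathrm d}
\newcommand{\F}{\mathscr F}
\newcommand{\cE}{\mathcal E}
\newcommand{\cB}{\mathcal B}
\newcommand{\one}{\mathbf 1}
\newcommand{\Ct}{C^+_{\mathrm{tem}}}
\newcommand{\nb}[1]{\|#1\|_{\mathcal B}}

\title{Pathwise uniqueness below the exponent $3/4$ for nonnegative solutions of the stochastic heat equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
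Let $\dot W$ be space-time white noise in one space dimension. We prove that there is a $\gamma_0<3/4$ such that nonnegative solutions of
\[
\partial_tu=\tfrac12\Delta u+u^\gamma\dot W
\]
are pathwise unique for every $\gamma\in(\gamma_0,1)$. Thus the threshold $3/4$, which is sharp for signed solutions, is not the threshold for nonnegative ones. For noise with spatial covariance $|x-y|^{-\alpha}$ we likewise go below the known exponent $1/2+\alpha/4$, and reach the coefficient $\sqrt u$ when $\alpha$ is small. The main estimate is a bound $\P(0<u(t,x)\le\varepsilon)\le C\varepsilon^\delta$ that requires no branching property.
\end{abstract}

{\small
\noindent\textbf{AMS 2020 subject classification:} 60H15; 60J68; 60G17.\\
\textbf{Key words and phrases:} stochastic heat equation; pathwise uniqueness; nonnegative solution; zero set; order of vanishing.}

\section{Introduction}

Stochastic heat equations whose noise coefficient vanishes at zero describe the density of a population that diffuses and reproduces at random. The coefficients that arise in this way are usually not Lipschitz at zero. It is then a delicate question whether the noise determines the solution.

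We study nonnegative solutions of
\begin{equation}\label{spde}
\partial_tu(t,x)=\tfrac12\Delta u(t,x)+\sigma(u(t,x))\dot W(t,x),\qquad t\ge0,\ x\in\R^d .
\end{equation}
The main example is $\sigma(z)=z^\gamma$ with $1/2\le\gamma<1$. For white noise and $\gamma=1/2$, the solution is the density of super-Brownian motion \cite{KS88}.

On a filtered space $(\Omega,\F,(\F_t),\P)$ satisfying the usual conditions, let $W$ be a Gaussian martingale measure with $\langle W(\phi)\rangle_t=t\,\cE(\phi)$; see \cite{Wa86,Da99}. We consider two covariances:
\begin{itemize}
\item[(W)] $d=1$ and $\cE(\phi)=\int\phi(y)^2\d y$. In this case we put $\alpha=1$.
\item[(R)] $d\ge1$ and $\cE(\phi)=\iint\phi(y)\phi(z)|y-z|^{-\alpha}\d y\,\d z$, where $0<\alpha<2\wedge d$.
\end{itemize}
Write $p_t$ and $P_t$ for the Brownian transition density and semigroup. Let $\Ct$ be the set of nonnegative continuous functions $f$ such that $\sup_xe^{-\lambda|x|}f(x)<\infty$ for all $\lambda>0$, with the topology given by these weighted norms. A \emph{solution} with deterministic initial value $u_0\in\Ct$ is an adapted process $u_t=u(t,\cdot)$ with continuous paths in $\Ct$ such that, for each $(t,x)$, almost surely,
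\begin{equation}\label{mild}
u(t,x)=P_tu_0(x)+\int_0^t\!\!\int p_{t-s}(x-y)\,\sigma(u(s,y))\,W(\d s,\d y).
\end{equation}
In particular, solutions are nonnegative unless we call them signed. \emph{Pathwise uniqueness} means that two solutions with the same filtration, noise and initial value coincide almost surely.

In case (W), Mytnik and Perkins \cite{MP11} proved pathwise uniqueness among signed solutions when $\sigma$ is H\"older continuous of index $\gamma>3/4$. Mueller, Mytnik and Perkins \cite{MMP14} showed that this exponent is sharp: if $\sigma(z)=|z|^\gamma$ with $\gamma<3/4$, there is a nonzero signed solution starting from zero. Their example takes both signs, and the nonnegative case was left open. For nonnegative solutions, uniqueness in law holds when $1/2<\gamma<1$ \cite{My98}. With an added immigration term, pathwise uniqueness fails for $\gamma<1/2$ \cite{BMP10} and for $\gamma=1/2$ \cite{Ch15}. The recent preprint \cite{Pre26} obtains pathwise nonuniqueness among nonnegative solutions for super-Brownian motion itself. In view of these counterexamples, one may ask whether nonnegativity restores pathwise uniqueness for any $\gamma<3/4$. We show that it does.

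In case (R), Mytnik, Perkins and Sturm \cite{MPS06} proved pathwise uniqueness for $\gamma>1/2+\alpha/2$, and Rippl and Sturm \cite{RS13} extended it to $\gamma>1/2+\alpha/4$. These works reach $\gamma=1/2$ only for bounded covariance kernels. We also go below this threshold.

Our starting point is the work of Hong, Yang and Zhang \cite{HYZ26} on the local time of stable super-Brownian motion near the edge of its support, which builds on \cite{Ho19}. They identify the order of vanishing as the fixed point of a map that balances mass against martingale fluctuations. Above this order, a one-sided martingale estimate prevents the mass from reaching zero. Below it, a nonnegative martingale becomes extinct quickly. For \eqref{spde} the corresponding map is $\xi\mapsto\gamma\xi+\nu$, which goes back to \cite{MPS06}, and its fixed point is $\kappa$, where
\begin{equation}\label{kappa}
\nu=1-\frac\alpha2,\qquad \kappa=\frac{\nu}{1-\gamma}.
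\end{equation}
The known condition $\gamma>1/2+\alpha/4$ is exactly $\kappa>2$.

We prove versions of both estimates that use no branching property and are uniform in the initial value. We then apply them at successive scales $r$ around one space-time point. A small positive value of $u$ typically requires the local mass to be comparable to $r^\kappa$ at a positive fraction of these scales. At each such scale it has a fixed chance of leaving this window permanently. Small positive values are therefore polynomially rare. For super-Brownian motion, the exact left tail was found in \cite{MMP17} from the log-Laplace equation. The idea that the size of the boundary of the zero set matters for uniqueness also comes from that paper.

To deduce uniqueness, we divide time into steps of length $r^2$. On each step the difference of two solutions follows a linear equation that contracts in $L^1$, up to an error of order $r^\kappa$. The total error $r^{\kappa-2}$ accounts for the known threshold. However, errors are created only where one of the solutions is positive and at most of order $r^\kappa$, so the left tail estimate gains a power of $r$.

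Our first theorem concerns white noise.

\begin{theorem}\label{white}
There is a $\gamma_0<3/4$ with the following property. In case {\rm(W)}, if $\sigma(z)=z^\gamma$ and $\gamma_0<\gamma<1$, then pathwise uniqueness holds for every initial value in $\Ct$, and \eqref{spde} has a nonnegative strong solution.
\end{theorem}

Hence, for $\gamma_0<\gamma<3/4$, pathwise uniqueness holds among nonnegative solutions and fails among signed ones. Theorem \ref{white} is a special case of a stability estimate for the following coefficients.

\begin{condition}
For some $\gamma\in[1/2,1)$ and $\Lambda\ge1$, the continuous function $\sigma:[0,\infty)\to[0,\infty)$ satisfies
\begin{itemize}
\item[\rm(A)] $\sigma(z)\le\Lambda z^\gamma$ for all $z\ge0$, and $\sigma(z)\ge\Lambda^{-1}z^\gamma$ for $z\le\Lambda^{-1}$;
\item[\rm(B)] $|\sigma(y)-\sigma(z)|\le\Lambda|y^\gamma-z^\gamma|$ for all $y,z\ge0$.
\end{itemize}
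\end{condition}

In case (R) we fix $\bar\alpha<2\wedge d$ and assume $\alpha\le\bar\alpha$. In case (W) we put $\bar\alpha=1$.

\begin{theorem}\label{main}
There is a $\theta=\theta(d,\Lambda,\bar\alpha)>0$ with the following property. Assume {\rm(A)}, {\rm(B)} and
\begin{equation}\label{range}
\gamma>\frac12+\frac\alpha4-\theta .
\end{equation}
If $u$ and $v$ are solutions driven by the same noise, then
\begin{equation}\label{contraction}
\E|u(t,x)-v(t,x)|\le P_t|u_0-v_0|(x),\qquad t\ge0,\ x\in\R^d .
\end{equation}
In particular, pathwise uniqueness holds, and $u_0\le v_0$ implies $u\le v$ almost surely.
\end{theorem}

The gain $\theta$ does not degenerate as $\alpha\downarrow0$, so the square root is covered for some singular kernels.

\begin{corollary}\label{sqrt}
For each $d\ge1$ there is an $\alpha_0>0$ such that pathwise uniqueness holds for $\sigma(z)=\sqrt z$ in case {\rm(R)} whenever $0<\alpha<\alpha_0$.
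\end{corollary}

The estimate behind these results holds for every $\gamma\in[1/2,1)$.

\begin{theorem}\label{tail}
Let $\bar\gamma\in[1/2,1)$. There are $\delta,C>0$, depending only on $(d,\Lambda,\bar\alpha,\bar\gamma)$, such that if {\rm(A)} holds with $\gamma\le\bar\gamma$, then every solution satisfies
\[
\P(0<u(t,x)\le\varepsilon)\le C\,t^{-1/4}\big(1+P_{2t}u_0(x)\big)\,\varepsilon^\delta,
\qquad 0<t\le1,\ x\in\R^d,\ \varepsilon>0 .
\]
\end{theorem}

There is also a version for coefficients of Wright--Fisher type.

\begin{theorem}\label{WF}
Let $\sigma(z)=(z(1-z))^\gamma$, where $\gamma\in[1/2,1)$ satisfies \eqref{range} with $\theta=\theta(d,2,\bar\alpha)$. Then the conclusions of Theorem \ref{main} hold for $[0,1]$-valued solutions.
\end{theorem}

We do not determine the optimal value of $\gamma_0$. The value of $\theta$ given by the proof is very small, and the range $1/2<\gamma\le\gamma_0$ is not decided here.

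Section 2 contains a variance estimate and the $L^1$ bound for linear equations. Section 3 shows that large mass survives and small mass dies. In Section 4 we combine these two facts across scales and obtain Theorem \ref{tail}. Section 5 proves Theorems \ref{white} and \ref{main} and Corollary \ref{sqrt}, and Section 6 treats Theorem \ref{WF}.

\section{Preliminaries}

In Sections 2--4 we assume (A) with $1/2\le\gamma\le\bar\gamma<1$. A constant is \emph{universal} if it depends only on $(d,\Lambda,\bar\alpha,\bar\gamma)$. In these sections $c$ and $C$ are positive universal constants, and subscripts such as $C_R$ show any further dependence. Put
\begin{equation}\label{bq}
b=2-2\bar\gamma\in(0,1],\qquad q=b/8 .
\end{equation}
Then $2-\bar\alpha\le\kappa\le2/b$, and hence $\kappa q\le1/4$. We write $\|\cdot\|_2$ for the norm of $L^2(\P)$ and $B_R$ for the ball of radius $R$ about the origin.

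\subsection{Stochastic integrals and scaling}

The functional $\cE^{1/2}$ is a translation invariant norm, and it is monotone on nonnegative functions. By Minkowski's inequality, $\cE(\mu*\phi)\le\cE(\phi)$ for $\phi\ge0$ and every probability measure $\mu$. In both cases (W) and (R),
\begin{equation}\label{energy}
\cE(p_s)\le Cs^{-\alpha/2},\qquad
\cE(\phi)\ge(2R)^{-2}\Big(\int_{B_R}\phi\Big)^2\quad(\phi\ge0,\ R\ge1).
\end{equation}
For a predictable field $F$, the isometry and the Cauchy--Schwarz inequality give
\begin{equation}\label{isometry}
\Big\|\int_0^t\!\!\int F(s,y)\,W(\d s,\d y)\Big\|_2^2\le\int_0^t\cE\big(\|F(s,\cdot)\|_2\big)\,\d s .
\end{equation}

Let $\psi(x)=e^{|x|}$. For $s\le1$ we have $p_s(x-y)\psi(y)\le C\psi(x)p_{2s}(x-y)$. Hence there is a $C_0=C_0(d,\bar\alpha)$ such that
\begin{equation}\label{weight}
\int_0^h\cE\big(p_s(x-\cdot)\psi\big)\,\d s\le C_0^2h^\nu\psi(x)^2,\qquad h\le1 .
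\end{equation}
For $h\le1$, let $\cB_h$ be the Banach space of predictable fields on $[0,h]\times\R^d$, identified up to modification, with finite norm $\nb{Y}=\sup_{t,x}\|Y(t,x)\|_2/\psi(x)$. Set
\[
IY(t,x)=\int_0^t\!\!\int p_{t-s}(x-y)Y(s,y)\,W(\d s,\d y).
\]
By \eqref{isometry} and \eqref{weight},
\begin{equation}\label{Inorm}
\nb{IY}\le C_0h^{\nu/2}\nb{Y}.
\end{equation}

Every solution belongs to $\cB_1$. Indeed, for large $N$ let $\tau_N$ be the first time that $\sup_xu(t,x)/\psi(x)$ reaches $N$. By (A), Jensen's inequality and \eqref{Inorm}, the finite number $y_N=\nb{u\one_{\{t\le\tau_N\}}}$ satisfies $y_N\le\nb{P_\cdot u_0}+C_0\Lambda y_N^\gamma$. Thus $y_N$ is bounded in $N$, and we let $N\to\infty$.

It follows that $\E u(t,x)=P_tu_0(x)$. By the stochastic Fubini theorem, for $T>0$ the process
\begin{equation}\label{mart}
P_{T-s}u_s(x)=P_Tu_0(x)+\int_0^s\!\!\int p_{T-s'}(x-y)\sigma(u(s',y))\,W(\d s',\d y),\qquad s\le T\wedge1,
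\end{equation}
is a continuous nonnegative square integrable martingale.

Finally, fix $s_0\ge0$, $x_0\in\R^d$ and $0<r\le1$, and set
\begin{equation}\label{scaling}
\tilde u(s,z)=r^{-\kappa}u(s_0+r^2s,x_0+rz).
\end{equation}
This change of variables multiplies the stochastic integral by $r^{\nu-\kappa}=r^{-\kappa\gamma}$. Therefore $\tilde u$ satisfies \eqref{mild} with a noise of the same covariance and the coefficient $\tilde\sigma(z)=r^{-\kappa\gamma}\sigma(r^\kappa z)$. This coefficient satisfies (A) with the same $\Lambda$. Under a regular conditional distribution on path space given $\F_{s_0}$, the process $\tilde u$ is a solution with a deterministic initial value. Every estimate with universal constants can thus be applied to $\tilde u$ conditionally on $\F_{s_0}$. We call this \emph{restarting}. It does not require uniqueness in law.

\subsection{A variance estimate}

The next bound depends on the initial value only through the mean at the point considered.

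\begin{lemma}\label{variance}
Let $J(t,x)=P_tu_0(x)$. For $0<t\le1$,
\[
\operatorname{Var}u(t,x)\le Ct^\nu\big(J(t,x)+J(t,x)^{2\gamma}\big).
\]
\end{lemma}

\begin{proof}
Fix $\eta>0$ and put $H(t,x)=P_t(u_0+\eta\psi)(x)$. Then $H\ge J$, and $H\ge\eta\psi$ by Jensen's inequality. For $0<s<t$ consider the probability density
\[
\pi(y)=\frac{p_{t-s}(x-y)H(s,y)}{H(t,x)} .
\]
We use the Brownian bridge identity, as in \cite{CD15}:
\[
p_{t-s}(x-y)p_s(y-z)=p_t(x-z)\,p_{s(t-s)/t}\Big(y-z-\frac st(x-z)\Big).
\]
It shows that $\pi$ is a mixture of translates of $p_{s(t-s)/t}$. Hence both $\cE(\pi)$ and $\cE(p_{t-s})$ are at most $C(s(t-s)/t)^{-\alpha/2}$. For $\beta\in[0,1]$,
\[
p_{t-s}(x-y)H(s,y)^\beta\le H(t,x)^\beta\big(\beta\pi(y)+(1-\beta)p_{t-s}(x-y)\big)
\]
by the inequality between geometric and arithmetic means. Integration in $s$ gives
\begin{equation}\label{bridge}
\int_0^t\cE\big(p_{t-s}(x-\cdot)H(s,\cdot)^\beta\big)\,\d s\le Ct^\nu H(t,x)^{2\beta}.
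\end{equation}

Let $Q\ge1$ be the least constant such that $\E u^2\le Q(H+H^2)$ on $[0,1]\times\R^d$. It is finite because $u\in\cB_1$. By H\"older's inequality,
\[
\E u^{2\gamma}\le(\E u)^{2-2\gamma}(\E u^2)^{2\gamma-1}\le Q^{2\gamma-1}(H+H^{2\gamma}).
\]
Thus $\|\sigma(u)\|_2\le\Lambda Q^{\gamma-1/2}(H^{1/2}+H^\gamma)$. Now \eqref{isometry} and \eqref{bridge} yield
\begin{equation}\label{varQ}
\operatorname{Var}u(t,x)\le CQ^{2\gamma-1}t^\nu\big(H(t,x)+H(t,x)^{2\gamma}\big).
\end{equation}
Since $H^{2\gamma}\le H+H^2$, we obtain $Q\le1+CQ^{2\gamma-1}$. As $2\gamma-1\le1-b$, this bounds $Q$ by a universal constant. Let $\eta\downarrow0$ in \eqref{varQ}.
\end{proof}

\subsection{The linear equation}

Positivity for linear stochastic heat equations is classical; see \cite{Sh94}. We need it for a coefficient that is only bounded and predictable, so we include a proof. It uses the Feynman--Kac approximation of \cite{BC95}.

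\begin{lemma}\label{linear}
Let $h\le1$ and let $a$ be a predictable field with $|a|\le A$, where $AC_0h^{\nu/2}\le1/2$. Let $\zeta$ be a continuous $\F_0$-measurable field with $\sup_x\|\zeta(x)\|_2/\psi(x)<\infty$. Then the equation $Z=P_\cdot\zeta+I(aZ)$ has a unique solution in $\cB_h$, and
\[
\E|Z(t,x)|\le P_t(\E|\zeta|)(x).
\]
\end{lemma}

\begin{proof}
Existence and uniqueness follow from \eqref{Inorm}. The solution is linear in $\zeta$ and has mean $P_t(\E\zeta)$. Writing $\zeta=\zeta^+-\zeta^-$, we see that it suffices to prove $Z\ge0$ when $\zeta\ge0$.

Put $I_0Y=I(aY)$, and for $\eta>0$ put
\[
I_\eta Y(t,x)=\int_0^t\!\!\int a(s,y)\,P_\eta\big[p_{t-s}(x-\cdot)Y(s,\cdot)\big](y)\,W(\d s,\d y).
\]
By \eqref{isometry} and Minkowski's inequality, for all $\eta\ge0$,
\begin{equation}\label{Ieta}
\|I_\eta Y(t,x)\|_2^2\le A^2\int_0^t\cE\big(p_{t-s}(x-\cdot)\|Y(s,\cdot)\|_2\big)\,\d s .
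\end{equation}
So $I_\eta$ has norm at most $1/2$ on $\cB_h$. The equation $Z_\eta=P_\cdot\zeta+I_\eta Z_\eta$ has a unique solution, which is bounded in $\cB_h$ uniformly in $\eta$.

\textbf{Step 1.} We show that $Z_\eta\ge0$ for $\eta>0$. For a continuous path $\omega$ in $\R^d$, the martingale
\[
N^\omega_t=\int_0^t\!\!\int a(s,y)p_\eta(y-\omega_s)\,W(\d s,\d y)
\]
has bracket at most $A^2\cE(p_\eta)t$. Let $D^\omega=\exp(N^\omega-\frac12\langle N^\omega\rangle)$. Let $\Pi_{t,x}$ be the law of $(x+B_{t-s})_{0\le s\le t}$, where $B$ is a Brownian motion, and set
\[
\tilde Z(t,x)=\int\zeta(\omega_0)D_t^\omega\,\Pi_{t,x}(\d\omega)\ge0 .
\]
The bound on the bracket shows that $\tilde Z\in\cB_h$. Under $\Pi_{t,x}$, the point $\omega_s$ has density $p_{t-s}(x-\cdot)$, and given $\omega_s=z$ the path on $[0,s]$ has law $\Pi_{s,z}$. Inserting $D_t^\omega=1+\int_0^tD_s^\omega\d N_s^\omega$ and applying the stochastic Fubini theorem, we get $\tilde Z=P_\cdot\zeta+I_\eta\tilde Z$. Hence $Z_\eta=\tilde Z$.

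\textbf{Step 2.} Let $\eta\downarrow0$ along a sequence. Fix $(t,x)$ and put $F_s=p_{t-s}(x-\cdot)Z(s,\cdot)$ for $s<t$. The Lebesgue differentiation theorem for $L^2(\P)$-valued functions gives $\|P_\eta F_s(y)-F_s(y)\|_2\to0$ for almost every $y$. For $\eta\le t-s$ these functions of $y$ are dominated by a multiple of $p_{3(t-s)}(x-y)$. Therefore $\cE(\|P_\eta F_s-F_s\|_2)\to0$. This quantity is also at most $4\cE(\|F_s\|_2)$, which is integrable in $s$. By \eqref{isometry}, $\|(I_\eta-I_0)Z(t,x)\|_2\to0$.

Let $\ell(t,x)=\limsup_\eta\|Z_\eta(t,x)-Z(t,x)\|_2$, so that $\sup\ell/\psi<\infty$. We have
\[
Z_\eta-Z=I_\eta(Z_\eta-Z)+(I_\eta-I_0)Z .
\]
By \eqref{Ieta}, the reverse Fatou lemma and \eqref{weight}, $\sup\ell/\psi\le\frac12\sup\ell/\psi$. Thus $\ell=0$, and $Z(t,x)\ge0$ almost surely.
\end{proof}

\section{Survival of large mass and extinction of small mass}

We work at unit scale. For $f\in\Ct$ define
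\[
\mathsf m(f)=P_1f(0),\qquad \mathsf n(f)=P_2f(0).
\]
In this section $u$ is a solution with initial value $f\ne0$, and $m=\mathsf m(f)$, $n=\mathsf n(f)$. For $1\le T\le2$ let
\[
X^T_s=P_{T-s}u_s(0),\qquad 0\le s\le1,
\]
be the martingale in \eqref{mart}. Since $p_T\le2^{d/2}p_2$,
\begin{equation}\label{mn}
X_0^T\le2^{d/2}n,\qquad\text{and in particular}\qquad m\le2^{d/2}n .
\end{equation}

\begin{lemma}\label{large}
Let $G=\{X^1_s>m/2\text{ for all }s\in[0,1]\}$. Then $\P(G)\ge c\,(m\wedge1)$. If $m\ge1$, then $\P(G^c)\le Cm^{-b}$.
\end{lemma}

\begin{proof}
Let $S=\operatorname{Var}u(1,0)=\operatorname{Var}X^1_1$. Doob's inequality for the submartingale $(m-X^1_s+2S/m)^2$ gives the one-sided bound
\[
\P(G^c)\le\frac{S+4S^2/m^2}{(m/2+2S/m)^2}=\frac{4S/m^2}{1+4S/m^2}.
\]
By Lemma \ref{variance}, $S/m^2\le C(m^{-1}+m^{2\gamma-2})$. This is at most $C/(m\wedge1)$ in general, and at most $Cm^{-b}$ when $m\ge1$.
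\end{proof}

The second estimate uses the lower bound on $\sigma$. As in Krylov's proof of compact support \cite{Kr97}, the point is that a nonnegative martingale with a small initial value has a small bracket.

\begin{lemma}\label{small}
For every $\xi>0$ there is an $n_0>0$, depending only on $\xi$ and $(d,\Lambda,\bar\alpha,\bar\gamma)$, such that
\[
\E\Big[\frac{X^T_s}{n}\wedge1\Big]\le\xi
\qquad\text{whenever}\quad n\le n_0,\quad 1\le T\le\tfrac32,\quad \tfrac12\le s\le1 .
\]
\end{lemma}

\begin{proof}
Write $X=X^T$. Fix $R\ge1$ and let $U=[\frac14,\frac12]\times B_R$. We first show that $n^{-1}\int_Uu$ tends to zero in probability as $n\to0$, uniformly over solutions. Let $\lambda>0$, $0<\eta\le\Lambda^{-1}$ and $0<\rho<1/4$.

\textbf{Step 1.} Write $X_s-X_0$ as a Brownian motion evaluated at $\langle X\rangle_s$. Since $X\ge0$, the bracket is at most the first time that this Brownian motion goes below $-X_0$. By the reflection principle and \eqref{mn},
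\[
\P\big(\langle X\rangle_{1/2}>y^2\big)\le Cn/y,\qquad y>0 .
\]
The kernel $p_{T-s}$ is bounded below on $U$. Hence \eqref{energy} and the Cauchy--Schwarz inequality in time give $\langle X\rangle_{1/2}\ge c_R(\int_U\sigma(u))^2$. By (A), $u\one_{\{u\le\eta\}}\le\Lambda\eta^{1-\gamma}\sigma(u)$. Since $1-\gamma\ge b/2$, we conclude that
\begin{equation}\label{low}
\P\Big(\int_Uu\one_{\{u\le\eta\}}>\lambda n\Big)\le\frac{C_R\,\eta^{b/2}}{\lambda}.
\end{equation}

\textbf{Step 2.} For $(s,y)\in U$ put $\bar u(s,y)=P_\rho u_{s-\rho}(y)$. Comparison of Gaussian kernels gives
\[
\bar u(s,y)\le C_{R,\rho}X_{s-\rho},\qquad \E\bar u(s,y)=P_sf(y)\le C_Rn .
\]
By the maximal inequality for $X$,
\begin{equation}\label{ubar}
\P\Big(\sup_U\bar u>\eta/2\Big)\le C_{R,\rho}\,n/\eta .
\end{equation}
If $u>\eta$ and $\bar u\le\eta/2$, then $u\le4(u-\bar u)^2/\eta$. Restart at time $s-\rho$ and apply Lemma \ref{variance}. Since $\bar u^{2\gamma}\le\bar u$ when $\bar u\le1$, at every point of $U$ we have
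\begin{equation}\label{high}
\E\big[u\one_{\{u>\eta,\ \bar u\le\eta/2\}}\big]\le\frac{C\rho^\nu}{\eta}\,\E\bar u\le\frac{C_R\,\rho^\nu}{\eta}\,n .
\end{equation}
Together, \eqref{low}--\eqref{high} give
\[
\P\Big(\int_Uu>2\lambda n\Big)\le\frac{C_R\,\eta^{b/2}}{\lambda}+\frac{C_R\,\rho^{1-\bar\alpha/2}}{\lambda\eta}+\frac{C_{R,\rho}\,n}{\eta}.
\]
Choosing first $\eta$, then $\rho$ and then $n$ small proves the uniform convergence.

\textbf{Step 3.} For $s'\in[\frac14,\frac12]$ we have $p_{T-s'}\le1$, and $p_{T-s'}\le Ce^{-cR^2}p_{2-s'}$ outside $B_R$. Therefore
\[
X_{s'}\le\int_{B_R}u(s',y)\,\d y+Ce^{-cR^2}P_{2-s'}u_{s'}(0),
\]
and $P_{2-s'}u_{s'}(0)$ has mean $n$. The process $(X/n)\wedge1$ is a supermartingale. Averaging over $s'$ and using concavity, we obtain for $s\ge1/2$
\[
\E\Big[\frac{X_s}n\wedge1\Big]\le\E\Big[\Big(\frac4n\int_Uu\Big)\wedge1\Big]+Ce^{-cR^2}.
\]
Choose $R$ so that the last term is at most $\xi/2$, and then choose $n_0$ by Step 2.
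\end{proof}

\section{Proof of Theorem \ref{tail}}

Lemma \ref{large} applies when $\mathsf m$ is large and Lemma \ref{small} when $\mathsf n$ is small. A large mass far from the origin can make $\mathsf n$ large while $\mathsf m$ is small. All three situations are controlled by the Lyapunov function
\[
\Psi(f)=\bigg(\frac{\mathsf n(f)}{(1+\mathsf m(f))^2}\bigg)^q ,
\]
where $q$ is defined in \eqref{bq}.

\begin{proposition}\label{drift}
There are universal constants $L\ge2$, $0<k<1<K$ and $D\ge1$ with the following property. If $u$ is a solution with initial value $f$, and $f^*(z)=L^\kappa u(1-L^{-2},z/L)$, then
\[
\E\Psi(f^*)\le
\begin{cases}
\frac12\Psi(f),&\mathsf m(f)\notin[k,K],\\
D\,\Psi(f),&\mathsf m(f)\in[k,K].
\end{cases}
\]
\end{proposition}

The proposition is proved at the end of the section.

\medskip
\noindent\textbf{Proof of Theorem \ref{tail}.}
Fix $0<t\le1$ and $x\in\R^d$. For $j\ge0$ set
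\[
r_j=\sqrt t\,L^{-j},\qquad t_j=t-r_j^2,\qquad \varepsilon_j=r_j^\kappa,\qquad f_j(z)=\varepsilon_j^{-1}u(t_j,x+r_jz).
\]
Write $m_j=\mathsf m(f_j)$ and $\Psi_j=\Psi(f_j)$. If $M_s=P_{t-s}u_s(x)$, then $m_j=M_{t_j}/\varepsilon_j$ and $M_t=u(t,x)$. When we restart at $(t_j,x)$ with scale $r_j$, the functions $f$ and $f^*$ of Proposition \ref{drift} are $f_j$ and $f_{j+1}$. Since $t_0=0$ and $\kappa q\le1/4$,
\begin{equation}\label{Psi0}
\Psi_0\le\big(t^{-\kappa/2}P_{2t}u_0(x)\big)^q\le t^{-1/8}\big(1+P_{2t}u_0(x)\big).
\end{equation}

\textbf{Step 1.} Call an index $j$ \emph{critical} if $m_j\in[k,K]$, and let $V$ be the number of critical indices. Choose a universal integer $i_0\ge1$ with $L^{(2-\bar\alpha)i_0}k/2>K$. Suppose that $j$ is critical. By Lemma \ref{large}, with conditional probability at least $ck$ given $\F_{t_j}$, we have $M_s>M_{t_j}/2$ for all $s\in[t_j,t]$. On that event,
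\[
m_{j+i}>L^{\kappa i}k/2>K\qquad\text{for all }i\ge i_0 .
\]
Let $\tau_1$ be the first critical index, and let $\tau_{l+1}$ be the first critical index that is at least $\tau_l+i_0$. These are stopping times for $(\F_{t_j})_{j\ge0}$. The preceding observation gives
\begin{equation}\label{visits}
\P(V>li_0)\le\P(\tau_{l+1}<\infty)\le(1-ck)^l,\qquad l\ge0 .
\end{equation}

\textbf{Step 2.} Let $V_j$ be the number of critical indices smaller than $j$. By Proposition \ref{drift}, the sequence $2^j(2D)^{-V_j}\Psi_j$ is a supermartingale. Define $\eta>0$ by $(2D)^\eta=\sqrt2$. Then
\[
\E\big[\Psi_j\one_{\{V\le\eta j\}}\big]\le2^{-j/2}\Psi_0 .
\]
Together with \eqref{visits}, this gives a universal $c_1>0$ such that
\begin{equation}\label{decay}
\E[\Psi_j\wedge1]\le C(1+\Psi_0)e^{-c_1j}.
\end{equation}

\textbf{Step 3.} Consider the conditional probability, given $\F_{t_j}$, that $\varepsilon_{j+1}<u(t,x)\le\varepsilon_j$. By Markov's inequality it is at most $L^\kappa m_j$. If $m_j\ge2$, the event forces $M_t\le M_{t_j}/2$, so Lemma \ref{large} bounds the probability by $Cm_j^{-b}$. In all cases it is at most $C(m_j\wedge m_j^{-1})^q$. By \eqref{mn}, this is at most $C(\Psi_j\wedge1)$. Summing \eqref{decay} over $j\ge J$, we obtain
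\begin{equation}\label{tailJ}
\P(0<u(t,x)\le\varepsilon_J)\le C(1+\Psi_0)e^{-c_1J},\qquad J\ge0 .
\end{equation}

Set $\delta=q\wedge(c_1b/(2\log L))$. Then $L^{\kappa\delta}\le e^{c_1}$ and $\varepsilon_0^{-\delta}\le t^{-1/8}$. If $\varepsilon\le\varepsilon_0$, choose $J$ with $\varepsilon_{J+1}<\varepsilon\le\varepsilon_J$. Then
\[
e^{-c_1(J+1)}\le(\varepsilon_{J+1}/\varepsilon_0)^\delta\le t^{-1/8}\varepsilon^\delta,
\]
and the theorem follows from \eqref{Psi0} and \eqref{tailJ}. If $\varepsilon>\varepsilon_0$, then $t^{-1/8}\varepsilon^\delta\ge1$ and the bound is trivial.
\qed

\medskip
\noindent\textbf{Proof of Proposition \ref{drift}.}
If $f=0$, then $u$ has mean zero and vanishes identically. Assume $f\ne0$ and use the notation of Section 3. For $L\ge2$ put $s=1-L^{-2}$ and $T=1+L^{-2}$. Then
\[
m^*:=\mathsf m(f^*)=L^\kappa X^1_s,\qquad n^*:=\mathsf n(f^*)=L^\kappa X^T_s .
\]
Since $1\le T\le4/3$, we have $p_T\le2^{d/4}\sqrt{p_1p_2}$. By the Cauchy--Schwarz inequality and \eqref{mn},
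\begin{equation}\label{meanstar}
\E n^*=L^\kappa P_Tf(0)\le2^{d/4}L^\kappa\sqrt{mn}\le2^{d/2}L^\kappa n .
\end{equation}
As $\Psi(f^*)\le(n^*)^q$, Jensen's inequality gives
\begin{equation}\label{general}
\E\Psi(f^*)\le\Big(2^{d/4}L^\kappa(1+m)^2\sqrt{m/n}\Big)^q\,\Psi(f).
\end{equation}

\textbf{Step 1: large $m$.} Let $m\ge1$, so that $\Psi(f)\ge(n/(4m^2))^q$. On the event $G$ of Lemma \ref{large} we have $m^*\ge L^\kappa m/2$. By \eqref{meanstar},
\[
\E[\Psi(f^*)\one_G]\le\bigg(\frac{4\,\E n^*}{L^{2\kappa}m^2}\bigg)^q\le\big(2^{4+d/2}L^{-\kappa}\big)^q\,\Psi(f).
\]
Since $\kappa\ge2-\bar\alpha$, we can fix a universal $L$ for which the right-hand side is at most $\Psi(f)/4$. From now on constants may depend on $L$. By H\"older's inequality and Lemma \ref{large},
\[
\E[\Psi(f^*)\one_{G^c}]\le(\E n^*)^q\,\P(G^c)^{1-q}\le Cm^{2q-b(1-q)}\Psi(f)\le Cm^{-b/2}\Psi(f).
\]
Fix $K>1$ so that this is at most $\Psi(f)/4$ for $m>K$.

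\textbf{Step 2: small $m$.} Let $m\le1$, so that $\Psi(f)\ge(n/4)^q$. Put $Y=X^T_s/n$. Then $\Psi(f^*)\le(4L^\kappa)^qY^q\Psi(f)$ and $\E Y\le2^{d/2}$. If $\E[Y\wedge1]\le\xi$, then
\[
\E Y^q\le\E(Y\wedge1)^q+(\E Y)^q\,\P(Y>1)^{1-q}\le\xi^q+2^{dq/2}\xi^{1-q}.
\]
Lemma \ref{small} therefore provides a universal $n_0$ such that $\E\Psi(f^*)\le\Psi(f)/2$ when $n\le n_0$. When $n>n_0$, the factor in \eqref{general} is at most $C(m/n_0)^{q/2}$. Fix $k<1$ so that this is at most $1/2$ for $m<k$.

\textbf{Step 3: intermediate $m$.} For $m\le K$, the factor in \eqref{general} is bounded by a universal constant $D\ge1$, because $m/n\le2^{d/2}$.
\qed

\section{Pathwise uniqueness}

\noindent\textbf{Proof of Theorem \ref{main}.}
Let $\delta$ be given by Theorem \ref{tail} with $\bar\gamma=1/2+\bar\alpha/4$, and set
\[
\theta=\frac\delta4\Big(1-\frac{\bar\alpha}2\Big).
\]
By restarting the pair $(u,v)$ at integer times, it suffices to prove \eqref{contraction} for a fixed $t\in(0,1]$. In this proof $C$ may depend on all the parameters and on $u_0$ and $v_0$, but not on the integer $N$ below.

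\textbf{Step 1.} Let $N\ge1$ and $h=t/N$. Define $\varepsilon>0$ by
\begin{equation}\label{choice}
\Lambda\varepsilon^{\gamma-1}C_0h^{\nu/2}=\tfrac12 .
\end{equation}
Thus $\varepsilon$ is a constant multiple of $h^{\kappa/2}$. Put $w=u-v$ and write
\begin{equation}\label{split}
\sigma(u)-\sigma(v)=aw+g,
\end{equation}
where
\[
a=\frac{\sigma(u)-\sigma(v)}{u-v}\,\one_{\{u\vee v>\varepsilon,\ u\ne v\}},\qquad
g=\big(\sigma(u)-\sigma(v)\big)\one_{\{u\vee v\le\varepsilon\}} .
\]
Both fields are predictable. Since $|y^\gamma-z^\gamma|\le(y\vee z)^{\gamma-1}|y-z|$, condition (B) gives
\begin{equation}\label{ag}
|a|\le\Lambda\varepsilon^{\gamma-1},\qquad
|g|\le\Lambda\varepsilon^\gamma\,\one_{\{0<u\le\varepsilon\}\cup\{0<v\le\varepsilon\}} .
\end{equation}

\textbf{Step 2.} Fix $0\le j<N$ and shift the time origin to $jh$. Denote the shifted fields on $[0,h]\times\R^d$ by $w_j$, $a_j$ and $g_j$, and put $\zeta=w(jh,\cdot)$. Then $w_j\in\cB_h$ and
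\[
w_j=P_\cdot\zeta+I(a_jw_j+g_j).
\]
By \eqref{choice} and \eqref{ag}, Lemma \ref{linear} applies to the equation $Z=P_\cdot\zeta+I(a_jZ)$. The difference $e_j=w_j-Z$ belongs to $\cB_h$ and satisfies $e_j=I(a_je_j+g_j)$. By \eqref{Inorm},
\[
\nb{e_j}\le\tfrac12\nb{e_j}+C_0h^{\nu/2}\nb{g_j},
\qquad\text{so that}\qquad
\nb{e_j}\le\Lambda^{-1}\varepsilon^{1-\gamma}\nb{g_j}.
\]
Combining this with the $L^1$ bound of Lemma \ref{linear}, we get
\[
\E|w((j+1)h,\cdot)|\le P_h\big(\E|w(jh,\cdot)|\big)+\Lambda^{-1}\varepsilon^{1-\gamma}\nb{g_j}\,\psi .
\]
Since $P_s\psi\le C\psi$ for $s\le1$, iteration yields
\begin{equation}\label{total}
\E|w(t,x)|\le P_t|u_0-v_0|(x)+C\psi(x)\,\varepsilon^{1-\gamma}\sum_{j=0}^{N-1}\nb{g_j}.
\end{equation}

\textbf{Step 3.} We always have $\nb{g_j}\le\Lambda\varepsilon^\gamma$. If $\gamma>1/2+\alpha/4$, then $\kappa>2$, and the last term of \eqref{total} is $O(N\varepsilon)=O(N^{1-\kappa/2})$, which tends to zero.

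Otherwise $\gamma\le\bar\gamma$, and Theorem \ref{tail} applies to $u$ and to $v$. Since $P_{2s}(u_0+v_0)\le C\psi$ for $s\le1$, that theorem and \eqref{ag} give
\[
\nb{g_j}\le C\varepsilon^{\gamma+\delta/2}(jh)^{-1/8},\qquad 1\le j<N .
\]
Hence
\begin{equation}\label{error}
\varepsilon^{1-\gamma}\sum_{j=0}^{N-1}\nb{g_j}\le C\varepsilon+C\varepsilon^{1+\delta/2}h^{-1}
\le Ch^{\kappa/2}+Ch^{\frac\kappa2(1+\frac\delta2)-1}.
\end{equation}
By \eqref{kappa}, the last exponent is positive exactly when
\[
\gamma>\frac12+\frac\alpha4-\frac{\nu\delta}4 .
\]
This follows from \eqref{range}, because $\theta\le\nu\delta/4$. Letting $N\to\infty$ in \eqref{total} proves \eqref{contraction}.

If $u_0=v_0$, then \eqref{contraction} and continuity give $u=v$ almost surely. If $u_0\le v_0$, then $\E|v-u|\le P_t(v_0-u_0)=\E(v-u)$ at every point, and so $u\le v$ almost surely.
\qed

\medskip
\noindent\textbf{Proof of Theorem \ref{white}.}
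The function $z^\gamma$ satisfies (A) and (B) with $\Lambda=1$. Theorem \ref{main} in case (W) gives pathwise uniqueness for $\gamma>\gamma_0:=3/4-\theta(1,1,1)$. Note that $\gamma_0>1/2$, since $\delta\le1/8$.

Shiga \cite{Sh94} proved that if $\sigma$ is continuous, has at most linear growth and vanishes at zero, then for each $u_0\in\Ct$ a $\Ct$-valued solution exists on some probability space. By the Yamada--Watanabe theorem in the form of \cite{Ku07}, weak existence and pathwise uniqueness imply the existence of a solution adapted to the noise.
\qed

\medskip
\noindent\textbf{Proof of Corollary \ref{sqrt}.}
Take $\Lambda=1$, $\bar\alpha=1/2$ and $\alpha_0=\frac12\wedge4\theta(d,1,\frac12)$. Then $\gamma=1/2$ satisfies \eqref{range} for every $\alpha<\alpha_0$.
\qed

\section{The case of two absorbing states}

Theorem \ref{tail} uses only condition (A), so it can be applied at each zero of the coefficient.

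\medskip
\noindent\textbf{Proof of Theorem \ref{WF}.}
Extend $\sigma$ by zero to $[1,\infty)$. Then (A) holds with $\Lambda=2$. If $u$ is a $[0,1]$-valued solution, then $1-u$ is a solution driven by $-W$. Thus, when $\gamma\le\bar\gamma$, Theorem \ref{tail} applies to each of $u$, $v$, $1-u$ and $1-v$.

Define $\varepsilon$ by \eqref{choice} with $\Lambda=2$, and let $E=\{u\vee v>\varepsilon,\ u\wedge v<1-\varepsilon\}$. In \eqref{split} take
\[
a=\frac{\sigma(u)-\sigma(v)}{u-v}\,\one_{E\cap\{u\ne v\}},\qquad g=\big(\sigma(u)-\sigma(v)\big)\one_{E^c}.
\]
The inequality
\[
|\sigma(u)-\sigma(v)|\le|u^\gamma-v^\gamma|+|(1-u)^\gamma-(1-v)^\gamma|
\]
shows that $|a|\le2\varepsilon^{\gamma-1}$. On $E^c$, either both solutions are at most $\varepsilon$ or both are at least $1-\varepsilon$. Hence $|g|\le\varepsilon^\gamma$, and $g$ vanishes unless one of $u$, $v$, $1-u$, $1-v$ lies in $(0,\varepsilon]$. These bounds replace \eqref{ag}, which was the only place where (B) was used. Steps 2 and 3 of the proof of Theorem \ref{main} now give \eqref{total} and \eqref{error}, and hence \eqref{contraction}.
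\qed

\end{document}
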